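\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\head}[1]{\par\medskip{\bf #1}}
\begin{document}
\title{Schlumprecht space is prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every infinite dimensional complemented subspace of Schlumprecht space $S$ is
isomorphic to $S$. We also determine which $S$-sums of finite dimensional
spaces are isomorphic to $S$, and find a continuum of non-equivalent
subsymmetric bases of $S$.
\end{abstract}
\maketitle

The space $S$ was introduced by Th. Schlumprecht \cite{S} as an example of an
arbitrarily distortable Banach space. He later found that it is complementably
minimal, that is, inside each of its infinite dimensional subspaces there is a
copy of $S$ complemented in $S$ (see \cite{AS}). This led to the question
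whether $S$ is prime, which means that up to isomorphism $S$ is its only
infinite dimensional complemented subspace. The classical prime spaces are
$c_0$ and $\ell_p$, $1\le p\le\infty$, by theorems of A. Pe\l czy\'nski
\cite{P} and J. Lindenstrauss \cite{L1}. The further examples of W.T. Gowers
and B. Maurey \cite{GM} have no unconditional basis.

Several classes of complemented subspaces of $S$ are known to be isomorphic to
$S$. D. Kutzarova \cite{K} showed that $(\sum\oplus\,\ell_p^{n_k})_S\approx S$
for $p=1,\infty$ and all sequences $(n_k)$; see also her paper with P.K. Lin
\cite{KL}. She observed that a complemented subspace with a subsymmetric basis
is isomorphic to $S$, and asked if the subsymmetric basis of $S$ is unique.
G. Androulakis and Th. Schlumprecht \cite{AS} proved that a basic sequence with
complemented span has a subsequence spanning a copy of $S$. They left open
whether $S$ is prime, even for subspaces spanned by block bases, and whether
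there is any non-classical prime space with an unconditional basis. We know of
no later solution of these problems.

We shall prove that $S$ is prime (Theorem 9). Our construction also shows
that, for non-zero finite dimensional spaces $X_k$, the sum
$(\sum\oplus X_k)_S$ is isomorphic to $S$ exactly when the $X_k$ have local
unconditional structure uniformly (Corollary 10). Thus the spaces
$\ell_\infty^{n_k}$ in \cite{K} can be replaced by $\ell_{p_k}^{n_k}$ with
arbitrary $p_k\in[1,\infty]$. The question of \cite{K} on subsymmetric bases
has a negative answer (Corollary 11).

The proof has two parts. We first embed every finite dimensional space with a
1-unconditional basis complementably in $S$, prescribing how much the norm of
each vector grows when the vector is cut into $r$ pieces. Given a projection
$P$ on $S$, we then build a complemented subspace out of infinitely many copies
of $S$, on which both the coordinatewise action of $P$ and the shift of the
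copies are bounded.

Let us fix the notation. Scalars are real, $(e_i)$ is the unit vector basis of
$c_{00}$, and $f(t)=\log_2(t+1)$. An interval is a finite, possibly empty,
interval of $\N$. We write $E<F$ if every element of $E$ is less than every
element of $F$, and we use the same letter for a set and for the corresponding
coordinate projection. The space $S$ is the completion of $c_{00}$ in the norm
which satisfies
\[
\|x\|=\max\Big\{\|x\|_\infty,\ \sup_{r\ge2}\frac{\|x\|_{(r)}}{f(r)}\Big\},
\quad\text{where}\quad
\|x\|_{(r)}=\sup_{E_1<\dots<E_r}\ \sum_{j=1}^r\|E_jx\|.
\]
The basis is 1-unconditional and 1-subsymmetric, so the $E_j$ may and will be
taken to be intervals. The norms $\|\cdot\|_{(r)}$ are 1-unconditional and
increase with $r$. We have
$\|x\|=\|x\|_{(1)}\le\|x\|_{(r)}\le\|x\|_{\ell_1}\le|\supp x|\,\|x\|$, and
\[
\sum_j\|E_jx\|_{(r_j)}\le\|x\|_{(\sum r_j)}\qquad(E_1<E_2<\cdots).
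\]
Vectors $x_1,x_2,\dots$, some of which may be zero, are \emph{successive} if
they are supported in non-empty intervals $H_1<H_2<\cdots$. The norm of
$(x_k)$ in $(\sum\oplus X_k)_S$ is $\|\sum\|x_k\|e_k\|$. We use freely that
$t/f(t)$ is increasing and that, for $r,s\in\N$,
\[
f(r)\le r,\qquad f(r)\le2f(\sqrt r),\qquad
f(rs)\le\min\{f(r)+f(s),\,f(r)f(s)\}.
\]

Two known results about $S$ will be needed.

\head{Statement 1.} (\cite{S}) The space $S$ is reflexive, and
$\|\sum_{i=1}^ne_i\|=n/f(n)$ for all $n$.

\head{Statement 2.} (\cite{AS}, Theorem 2.1 and its proof) The space $S$ is
complementably minimal, and $\|\sum\|x_k\|e_k\|\le\|\sum x_k\|$ for all
successive $x_1,\dots,x_n$.

\medskip
All our upper estimates come from one lemma. Let $x_1,\dots,x_n$ be successive,
and let $p$ be a non-negative function on the subintervals of $\{1,\dots,n\}$
with $p(\emptyset)=0$. A \emph{splitting} of such an interval $I$ consists of
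disjoint non-empty intervals $I_1,\dots,I_s\subset I$, where $s\ge0$, a set
$J\subset I\setminus\bigcup I_j$, and numbers $r_k\in\N$, $k\in J$. Its
\emph{size} and its \emph{value} are, respectively,
\[
s+\sum_{k\in J}r_k\qquad\text{and}\qquad
\sum_{j=1}^sp(I_j)+\sum_{k\in J}\|x_k\|_{(r_k)}.
\]
The argument for (\ref{growth}) below is Schlumprecht's
(\cite{AS}, Lemma 2.6), and the induction which follows it is modelled on
\cite{AS}, Lemma 3.3.

\head{Lemma 1.} There is an absolute constant $C_1\ge1$ with the following
property. If for all $I$ and $r$ every splitting of $I$ of size $r$ has value
at most $(f(r)+2\sqrt{f(r)})\,p(I)$, then
$\|\sum_{k\in I}x_k\|\le C_1p(I)$ for all $I$.

\begin{proof}
Let $x=\sum x_k$, and let $H_1<\dots<H_n$ be non-empty intervals supporting the
$x_k$. For an interval $E$ put $I(E)=\{k:H_k\subset E\}$ and
\[
\tilde p(E)=p(I(E))+\sum_{k\notin I(E)}\|Ex_k\|.
\]
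Splittings of size one give $\|x_k\|\le3p(I)$ for $k\in I$, so
$\|Ex\|_\infty\le3\tilde p(E)$. We claim that for subintervals
$E_1<\dots<E_r$ of $E$,
\begin{equation}\label{ptilde}
\sum_{j=1}^r\tilde p(E_j)\le\big(f(r)+5\sqrt{f(r)}\big)\,\tilde p(E).
\end{equation}
Each $k\notin I(E)$ contributes at most $f(r)\|Ex_k\|$ to the left side. For
$k\in I(E)$ let $r_k$ be the number of those $E_j$ which meet $H_k$ without
containing it, and let $J=\{k\in I(E):r_k>0\}$. Then $\sum r_k\le2r$. Together
with the non-empty $I(E_j)$, these data form a splitting of $I(E)$ of size at
most $3r$, whose value bounds the remaining terms. Since
$f(3r)+2\sqrt{f(3r)}\le f(r)+2+2\sqrt{2f(r)}\le f(r)+5\sqrt{f(r)}$, the claim
follows.

For $d\ge0$ and $y\in c_{00}$ put $t_d=2^df(2)$ and
\[
q_d(y)=\max\Big\{\|y\|_\infty,\ \sup_{f(r)\ge t_d}\frac{\|y\|_{(r)}}{f(r)}\Big\}.
\]
The supremum is attained, because $\|y\|_{(r)}$ is bounded in $r$. Suppose that
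$q_d(y)>\|y\|_\infty$, and write $f(r)q_d(y)=\sum_{j=1}^r\|E_jy\|$ with
$f(r)\ge t_d$. For $0\le i\le d$ let $B_i$ be the set of $j$ such that
$\|E_jy\|_{(s)}=f(s)\|E_jy\|$ for some $s$ with $t_i\le f(s)<2t_i$. If $s_i$ is
the largest integer with $f(s_i)<2t_i$, then
\begin{align*}
f(r)q_d(y)+(t_i-1)\sum_{j\in B_i}\|E_jy\|
&\le\sum_{j=1}^r\|E_jy\|_{(s_i)}\\
&\le\|y\|_{(rs_i)}\le(f(r)+2t_i)\,q_d(y).
\end{align*}
As $t_i\ge3/2$, this gives $\sum_{j\in B_i}\|E_jy\|\le6q_d(y)$. If $j$ lies in
none of $B_0,\dots,B_d$, then $\|E_jy\|=q_{d+1}(E_jy)$. Hence
\begin{equation}\label{growth}
\big(f(r)-6(d+1)\big)\,q_d(y)\le\sum_{j=1}^rq_{d+1}(E_jy).
\end{equation}

For $d\ge5$ we have $t_d>6(d+1)$, and
\[
\gamma_d=3\prod_{i\ge d}\frac{t_i+5\sqrt{t_i}}{t_i-6(i+1)}
\]
is finite. We show by downward induction that
$q_d(Ex)\le\gamma_d\tilde p(E)$ for all $E$ and all $d\ge5$. This holds
whenever $q_d(Ex)=\|Ex\|_\infty$, in particular when $t_d\ge|\supp x|$.
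Otherwise apply (\ref{growth}) to $y=Ex$, with $E_j\subset E$. By the inductive
hypothesis and (\ref{ptilde}),
\[
q_d(Ex)\le\gamma_{d+1}\frac{f(r)+5\sqrt{f(r)}}{f(r)-6(d+1)}\,\tilde p(E)
\le\gamma_d\,\tilde p(E),
\]
since the fraction decreases in $f(r)$. Finally, the least $r$ with
$f(r)\ge t_5$ shows that $\|y\|\le(t_5+1)q_5(y)$. Taking for $E$ the smallest
interval containing $\bigcup_{k\in I}H_k$, we get the assertion with
$C_1=(t_5+1)\gamma_5$.
\end{proof}

The first application compares two block sequences. It extends the criterion
of \cite{AS}, Theorem 2.4, for a block basis to be equivalent to $(e_k)$.

\head{Lemma 2.} Let $R_1<R_2<\cdots$ be integers with $f(R_k)\ge k^4$, and let
$x_1,\dots,x_n$ be successive. Let $\mathcal Y_k$ be a finite non-empty set of
vectors supported in $F_k$, where $F_1<\dots<F_n$ are non-empty intervals, and
put $\eta_k(r)=\max_{y\in\mathcal Y_k}\|y\|_{(r)}$. Assume that

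\smallskip
(a)\quad $\|x_k\|_{(r)}\le\eta_k(r)$ whenever $r\le R_k$;

\smallskip
(b)\quad for each $r$, the inequality $\|x_k\|_{(r)}\le f(r)^{1/4}\eta_k(1)$
fails for at most one $k$ with $R_k<r$.

\smallskip\noindent
Then $\|\sum x_k\|\le2C_1\max_{y_k\in\mathcal Y_k}\|\sum y_k\|$. Moreover, (b)
follows from (a) if $|\supp x_k|^4\le f(R_{k+1})$ for all $k$.

\begin{proof}
We apply Lemma 1 with
$p(I)=\max_{y_k\in\mathcal Y_k}\|\sum_{k\in I}y_k\|_{(2)}$. Consider a
splitting of $I$ of size $r$. Let $m$ be the number of $k\le n$ with $R_k<r$,
so that $m\le f(r)^{1/4}$. Let $k_0\le m$ be the exceptional index in (b), if
there is one.

At most $m$ terms of the value come from intervals $I_j$ meeting $[1,m]$ or
from indices $k\in J\cap[1,m]$ other than $k_0$. Each of them is at most
$f(r)^{1/4}p(I)$, so their sum is at most $\sqrt{f(r)}\,p(I)$.

Apart from the term of $k_0$, the others involve disjoint subsets of
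$I'=I\cap(m,n]$, and $\|x_k\|_{(r_k)}\le\eta_k(r_k)$ for $k\in J\cap I'$. We can
therefore choose $y_k\in\mathcal Y_k$, $k\in I'$, attaining all the relevant
maxima at once. The sum of these terms is then at most
\[
\Big\|\sum_{k\in I'}y_k\Big\|_{(2r)}\le(f(r)+1)\Big\|\sum_{k\in I'}y_k\Big\|.
\]
If $k_0\in J$, its term is at most $f(r)\|y_{k_0}\|$ for some
$y_{k_0}\in\mathcal Y_{k_0}$, and
$\|y_{k_0}\|+\|\sum_{k\in I'}y_k\|\le p(I)$. In all cases the value is at most
$(f(r)+1+\sqrt{f(r)})\,p(I)$, so Lemma 1 applies.

For the last assertion, if $k<m$ then $R_{k+1}<r$, and hence
$\|x_k\|_{(r)}\le|\supp x_k|\,\|x_k\|\le f(r)^{1/4}\eta_k(1)$.
\end{proof}

Call a non-decreasing function $\psi:\N\to[0,\infty)$ a \emph{profile} if
\[
\psi(rs)\le f(r)\psi(s)\qquad(r,s\in\N).
\]
Grouping $rs$ intervals into $s$ runs of length $r$ shows that
$r\mapsto\|x\|_{(r)}$ is a profile. Sums, finite maxima and non-negative
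multiples of profiles are profiles. Other examples are $f^\theta$,
$0\le\theta\le1$, and
\[
g_M(r)=\frac{f(M)}{f(\lceil M/r\rceil)},\qquad M\in\N.
\]
We have $g_M(1)=1$, $g_M(M)=f(M)$ and $g_M(r)\le\min\{f(r),f(M)\}$, while
$g_M(r)\le2$ for $r\le\sqrt M$.

For a profile $\psi$ and a fixed $K\in\N$, put $p_\psi(\emptyset)=0$ and
\[
p_\psi(I)=\frac{|I|}K\,\psi\big(\lceil K/|I|\rceil\big)
\]
for non-empty intervals $I\subset\{1,\dots,K\}$. For every $s\in\N$,
\begin{equation}\label{twosided}
\frac12\min\Big\{\frac{|I|}K,\frac1s\Big\}\psi(s)\le p_\psi(I)
\le\Big(\frac{|I|}K+\frac1s\Big)\psi(s).
\end{equation}
Indeed, $\psi(ms)\le m\psi(s)$ for all $m,s$. The right inequality thus follows
from $\lceil K/|I|\rceil\le s\lceil K/(s|I|)\rceil$. The left one is clear if
$s\le K/|I|$, and otherwise it follows from
$s\le\lceil s|I|/K\rceil\lceil K/|I|\rceil$ and
$\lceil s|I|/K\rceil\le2s|I|/K$. Next, if $I_1,\dots,I_r$ are disjoint non-empty
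subintervals of $I$, then
\begin{equation}\label{entropy}
\sum_{j=1}^rp_\psi(I_j)\le(f(r)+1)\,p_\psi(I).
\end{equation}
To see this put $\lambda_j=|I_j|/|I|$. Since
$\lceil K/|I_j|\rceil\le\lceil1/\lambda_j\rceil\lceil K/|I|\rceil$, we have
$p_\psi(I_j)\le h(\lambda_j)p_\psi(I)$ with
$h(\lambda)=\lambda\log_2(2+1/\lambda)$. This function is increasing and
concave, so $\sum h(\lambda_j)\le rh(1/r)\le f(r)+1$.

\head{Lemma 3.} Let $x_1,\dots,x_K$ be successive, let $\psi$ be a profile and
let $r_0\ge K^2$ be an integer. Suppose that
\[
\|x_k\|_{(r_0)}\le\frac{\psi(K)}K\qquad\text{and}\qquad
\sum_{k\in I}\|x_k\|_{(r)}\le f(r)\,p_\psi(I)
\]
for all $k$, all intervals $I$ and all $r>r_0$. Then
$\|\sum x_k\|_{(r)}\le6C_1\psi(r)$ for $r\le K$.

\begin{proof}
We check the hypothesis of Lemma 1 for $p=2p_\psi$. For a splitting of size
$r\le r_0$ we have $\|x_k\|_{(r_k)}\le p(\{k\})$, and (\ref{entropy}) applies.
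For a splitting of size $r>r_0$ we use that there are at most $K$ intervals
$I_j$ and that $2f(K)\le f(K^2)+1$. The value is at most
\[
(2f(K)+2+f(r))\,p_\psi(I)\le(f(r)+3/2)\,p(I).
\]
Hence $\|\sum_{k\in I}x_k\|\le2C_1p_\psi(I)$ for all $I$.

Now let $H_1<\dots<H_K$ support the $x_k$. Given $E_1<\dots<E_r$ with $r\le K$,
put $I_j=\{k:H_k\cap E_j\ne\emptyset\}$. Then $\sum|I_j|\le K+r\le2K$, and
(\ref{twosided}) gives
\[
\sum_j\Big\|E_j\sum_kx_k\Big\|\le2C_1\sum_jp_\psi(I_j)\le6C_1\psi(r).\qedhere
\]
\end{proof}

We next realize an arbitrary profile, on an arbitrarily long range, by a vector
and a functional. The vector is made of interlaced blocks with constant
coefficients and very different lengths. Interlacing of this kind produces the
copies of $\ell_\infty^n$ in \cite{K}, \cite{KL} (the ``yardsticks'') and
\cite{M}; see also \cite{JKO}, Theorem 3.10. Here the pattern of the
interlacing is dictated by the profile.

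\head{Lemma 4.} Let $C_2=120C_1$. For every profile $\psi$ with $\psi(1)>0$ and
every $R\in\N$ there are $u\in c_{00}$ and a functional $u^*$ with the same
support, which may be placed as far to the right as we wish, such that
$u^*(u)=1$ and
\[
\|u\|_{(r)}\le C_2\psi(r),\qquad\psi(r)|u^*(y)|\le C_2\|y\|_{(r)}
\qquad(r\le R,\ y\in S).
\]

\begin{proof}
By scaling we assume $\psi(1)=1$. Take $K=2^m\ge R$ and put
$b(s)=\lfloor\log_2\psi(2^s)\rfloor$. Then $b(0)=0$ and
$b(s)-b(s-1)\in\{0,1\}$. For $1\le k\le K$ write $k-1$ with $m$ binary digits,
numbered from the most significant one. The \emph{colour} of $k$ is the list of
its digits in the positions $s$ for which $b(s)>b(s-1)$. There are
$D=2^{b(m)}\le\psi(K)$ colours, which we number $1,\dots,D$. A dyadic interval
of order $s$ is obtained by fixing the first $s$ digits. It contains
$D2^{-b(s)}$ colours, each of them $K2^{b(s)-s}/D$ times.

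Put $r_0=4^K$ and choose integers $r_0^2\le\ell_1<\dots<\ell_D$ with
$f(\sqrt{\ell_{d+1}})\ge Kf(\ell_d)$. Take intervals $H_1<\dots<H_K$ with
$|H_k|=\ell_d$ when $k$ has colour $d$, and define
\begin{gather*}
w_k=\frac{f(|H_k|)}{|H_k|}\sum_{i\in H_k}e_i,\qquad
w_k^*=\frac1{f(|H_k|)}\sum_{i\in H_k}e_i^*,\\
u=\frac DK\sum_{k=1}^Kw_k,\qquad u^*=\frac1D\sum_{k=1}^Kw_k^*.
\end{gather*}
Then $u^*(u)=1$. A sum of distinct $w_k^*$ of one colour $d$ has norm at most
$f(K\ell_d)/f(\ell_d)\le2$. Cutting $u^*$ according to the $2^s$ dyadic
intervals of order $s$, we obtain
$|u^*(y)|\le2^{1-b(s)}\|y\|_{(2^s)}$ for $0\le s\le m$. If $r\le K$ and
$2^s\le r<2^{s+1}$, then $\psi(r)\le4\cdot2^{b(s)}$, and therefore
$\psi(r)|u^*(y)|\le8\|y\|_{(r)}$.

It remains to estimate $u$. Let $k$ have colour $d$. By Statement 1,
$\|w_k\|_{(r)}\le\min\{f(r),f(\ell_d)\}$. Since
$t/f(t)\le(t+\sqrt{\ell_d})/f(\sqrt{\ell_d})$ for all $t\ge1$, Statement 1 also
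gives $\|w_k\|_{(r)}\le4$ for $r\le\sqrt{\ell_d}$. In particular,
$x_k=(D/K)w_k$ satisfies $\|x_k\|_{(r_0)}\le4\psi(K)/K$.

Let $r>r_0$, so that $f(r)\ge K$. Let $d_0$ be the largest $d$ with
$\sqrt{\ell_d}<r$, or $0$ if there is none. For colours $d>d_0$ we have
$\|w_k\|_{(r)}\le4\le4f(r)/K$, and for colours $d<d_0$ we have
$\|w_k\|_{(r)}\le f(\ell_d)\le f(r)/K$. So, if $n_I$ is the largest
multiplicity of a colour in a non-empty interval $I$,
\[
\sum_{k\in I}\|x_k\|_{(r)}\le\frac DK(4+n_I)f(r)\le5f(r)\frac{Dn_I}K.
\]
Choose $s$ with $|I|\le2^{-s}K<2|I|$. Then $I$ is covered by at most two dyadic
intervals of order $s$, whence
$Dn_I/K\le2^{1-s}\psi(2^s)\le4p_\psi(I)$. Lemma 3, applied to the profile
$20\psi$, completes the proof.
\end{proof}

We can now encode an unconditional norm by assigning a separate scale to each
of its norming functionals. The idea recalls Lindenstrauss' complemented
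embedding of unconditional bases into symmetric ones \cite{L2}.

\head{Lemma 5.} Let $C_3=5C_2$, let $\nu$ be a 1-unconditional norm on $\R^N$,
and let $r_0\in\N$ satisfy $f(r_0)\ge N$. There are successive vectors
$u_1,\dots,u_N$ and functionals $u_i^*$, with $\supp u_i^*=\supp u_i$ and
$u_i^*(u_i)=1$, such that

\smallskip
(a)\quad $\nu\big((u_i^*(y))_{i\le N}\big)\le C_3\|y\|$ for $y\in S$;

\smallskip
(b)\quad $\|u_i\|_{(r_0)}\le C_3\nu(e_i)$ for $i\le N$;

\smallskip
(c)\quad $\sum_i|a_i|\,\|u_i\|_{(r)}\le C_3f(r)\nu(a)$ for $a\in\R^N$ and
$r\ge r_0$.

\begin{proof}
Choose $\xi^1,\dots,\xi^D\in[0,\infty)^N$ such that
\[
\tfrac12\nu(a)\le\max_{d}\sum_i\xi_i^d|a_i|\le\nu(a)\qquad(a\in\R^N),
\]
and integers $r_0^2=M_1<\dots<M_D$ with $f(\sqrt{M_{d+1}})\ge Nf(M_d)$. Put
$\psi_i=\max_d\xi_i^dg_{M_d}$. Apply Lemma 4 to $\psi_1,\dots,\psi_N$ in turn,
obtaining successive $u_i$ and functionals $u_i^*$. Choose the ranges
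$M_D\le R_1<\dots<R_N$ along the way so that $f(R_{i+1})\ge N|\supp u_i|$.

Let $E_1<\dots<E_N$ support the $u_i$. Since
$\xi_i^df(M_d)\le\psi_i(M_d)$ and $N\le M_d$,
\[
f(M_d)\sum_i\xi_i^d|u_i^*(y)|\le C_2\sum_i\|E_iy\|_{(M_d)}
\le C_2\|y\|_{(NM_d)}\le2C_2f(M_d)\|y\|.
\]
This proves (a). Part (b) holds because $\psi_i(r_0)\le2\nu(e_i)$.

Let $r\ge r_0$. As in the previous proof, $g_{M_d}(r)\le2f(r)/N$ for all $d$
except possibly the largest one with $\sqrt{M_d}<r$. Thus for some $d_0$ we
have $\psi_i(r)\le f(r)(\xi_i^{d_0}+2\nu(e_i)/N)$ for all $i$. Since
$|a_i|\nu(e_i)\le\nu(a)$, the indices with $R_i\ge r$ contribute at most
$3C_2f(r)\nu(a)$ to the sum in (c). For the other indices we use
$|a_i|\,\|u_i\|\le C_2\nu(a)$. The largest of them contributes at most
$C_2f(r)\nu(a)$. Each smaller one has $|\supp u_i|\le f(r)/N$, so together they
contribute at most $C_2f(r)\nu(a)$ as well.
\end{proof}

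A \emph{graded lattice} will mean a space $L=\R^n$, $n\ge1$, with a sequence
$(\phi_r)_{r\in\N}$ of 1-unconditional norms such that $r\mapsto\phi_r(a)$ is a
profile for each $a\in L$. The space $S$, with the norms $\|\cdot\|_{(r)}$, is
complementably universal for these objects.

\head{Proposition 6.} Let $C=36C_1C_3$. For every graded lattice $L$ and every
$R\in\N$ there are an interval $H$, as far to the right as we wish, and linear
maps $U:L\to HS$ and $V:S\to L$ such that $VU=\Id$ and
\[
\|Ua\|_{(r)}\le C\phi_r(a),\qquad\phi_r(Vy)\le C\|y\|_{(r)}
\qquad(r\le R,\ a\in L,\ y\in S).
\]

\begin{proof}
Let $n=\dim L$, and take a multiple $K\ge R^2$ of $R!$ with $f(K)\ge nf(R)$.
For $s\le R$ let $\mathcal J_s$ be the partition of $\{1,\dots,K\}$ into $s$
intervals of equal length. On $L^K=\R^{Kn}$, with the coordinates $(k,i)$
ordered lexicographically, consider the norm
\[
\nu(z_1,\dots,z_K)=\max_{s\le R}\ \max_{J\in\mathcal J_s}\
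\frac1K\sum_{k\in J}\phi_s(z_k).
\]
Lemma 5 with $r_0=4^{Kn}$ provides $u_{k,i}$ and $u_{k,i}^*$, which can be
translated to the right. Let $H$ be the smallest interval supporting them, and
define
\[
Ua=\sum_{k=1}^K\sum_{i=1}^na_iu_{k,i},\qquad
Vy=\frac1K\sum_{k=1}^K\big(u_{k,i}^*(y)\big)_{i\le n}.
\]
Clearly $VU=\Id$. Let $r\le R$. For $J\in\mathcal J_r$ let $E_J$ be the
smallest interval supporting all $u_{k,i}$ with $k\in J$. By Lemma 5(a),
\[
\phi_r(Vy)\le\sum_{J\in\mathcal J_r}\nu\big((u_{k,i}^*(E_Jy))_{k,i}\big)
\le C_3\sum_{J\in\mathcal J_r}\|E_Jy\|\le C_3\|y\|_{(r)}.
\]

To estimate $U$, fix $a\in L$, and put $x_k=\sum_ia_iu_{k,i}$ and
$\psi(r)=\phi_r(a)+\phi_1(a)g_K(r)$. By Lemma 5(b),
\[
\|x_k\|_{(r_0)}\le\frac{C_3}K\sum_i|a_i|\phi_R(e_i)
\le\frac{C_3}K\,nf(R)\phi_1(a)\le\frac{C_3\psi(K)}K.
\]
By Lemma 5(c) and (\ref{twosided}), for $r>r_0$ and every interval $I$,
\[
\sum_{k\in I}\|x_k\|_{(r)}
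\le C_3f(r)\max_{s\le R}\ \min\Big\{\frac{|I|}K,\frac1s\Big\}\phi_s(a)
\le2C_3f(r)\,p_\psi(I).
\]
Lemma 3 gives $\|Ua\|_{(r)}\le12C_1C_3\psi(r)$ for $r\le K$. For
$r\le R\le\sqrt K$ we have $\psi(r)\le3\phi_r(a)$, and we are done.
\end{proof}

Now let $(L_k,(\phi_r^k)_r)$, $k=1,2,\dots$, be graded lattices. We choose
inductively integers $R_1<R_2<\cdots$ and, by Proposition 6 applied to $L_k$
and $R_k$, intervals $H_1<H_2<\cdots$ and maps $U_k,V_k$, in such a way that
\begin{equation}\label{ranges}
f(R_k)\ge k^4,\qquad f(R_{k+1})\ge|H_k|^4.
\end{equation}
At each step $R_k$ may be taken as large as we please. Note that
\begin{equation}\label{copy}
C^{-1}\phi_r^k(a)\le\|U_ka\|_{(r)}\le C\phi_r^k(a)\qquad(r\le R_k,\ a\in L_k).
\end{equation}

\head{Proposition 7.} The closed linear span of $\bigcup_kU_kL_k$ is
complemented in $S$.

\begin{proof}
For $y\in c_{00}$ put $Qy=\sum_kU_kV_kH_ky$. We have
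$\|U_kV_kH_ky\|_{(r)}\le C^2\|H_ky\|_{(r)}$ for $r\le R_k$. By (\ref{ranges})
and Lemma 2 with $\mathcal Y_k=\{C^2H_ky\}$, it follows that
$\|Qy\|\le2C_1C^2\|y\|$. The extension of $Q$ to $S$ maps into the given span
and fixes each $U_kL_k$.
\end{proof}

We come to the space which will absorb a given complemented subspace. Let
$F_1<F_2<\cdots$ be any partition of $\N$ into non-empty intervals, and put
$G_k=F_1\cup\dots\cup F_k$. Let $W_0$ be the space of sequences
$x=(x_j)_{j\ge1}$ of elements of $S$ with only finitely many non-zero terms,
and put $\mu(x)=\max_j\|x_j\|$. Define $\Lambda_k$ on $W_0$ by
\[
\Lambda_kx=(F_kx_1,\dots,F_kx_{k-1},G_kx_k,0,0,\dots).
\]
These are disjoint coordinate projections of finite rank: for $i\in F_l$, the
$i$-th coordinate of $x_j$ belongs to $\Lambda_{\max\{j,l\}}$. Set
\[
\alpha(x)=\Big\|\sum_k\mu(\Lambda_kx)\,e_k\Big\|,\qquad
\beta(x)=\sup_{(j_k)\in\N^{\N}}\Big\|\sum_k2^{-j_k}F_kx_{j_k}\Big\|,
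\]
and let $W$ be the completion of $W_0$ under $\|x\|_W=\alpha(x)+\beta(x)$.
By Statement 2 and unconditionality, both $\alpha(x)$ and $\beta(x)$ are at
most $\sum_j\|x_j\|$. Hence the elements of $W_0$ with all $x_j\in c_{00}$ are
dense in $W$. We also have
\begin{equation}\label{entries}
\|F_kx_j\|\le\alpha(x),\qquad\|x_j\|\le2^j\beta(x)\qquad(j,k\in\N).
\end{equation}

\head{Proposition 8.} For every partition $(F_k)$, the space $W$ is isomorphic
to a complemented subspace of $S$.

\begin{proof}
Let $L_k$ be the range of $\Lambda_k$. It is a graded lattice with the norms
\[
\phi_r^k(a)=\max\Big\{\mu(a),\ \max_{j\le k}2^{-j}\|F_ka_j\|_{(r)}\Big\}.
\]
Choose $R_k,H_k,U_k$ as above. For $x\in W_0$ with all $x_j\in c_{00}$, put
$Tx=\sum_kU_k\Lambda_kx$. By Proposition 7 it is enough to prove that $\|Tx\|$
is equivalent to $\|x\|_W$.

We have $\phi_r^k(\Lambda_kx)=\max_{y\in\mathcal Y_k}\|y\|_{(r)}$, where
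\[
\mathcal Y_k=\{\mu(\Lambda_kx)\,e_{\min F_k}\}\cup\{2^{-j}F_kx_j:j\le k\}.
\]
If $y_k\in\mathcal Y_k$, then separating the two kinds of terms gives
$\|\sum y_k\|\le\alpha(x)+\beta(x)$. So (\ref{ranges}), (\ref{copy}) and
Lemma 2 yield $\|Tx\|\le2C_1C\|x\|_W$.

Conversely, $\alpha(x)\le C\|Tx\|$ by (\ref{copy}) and Statement 2. Fix $(j_k)$
and put $z_k=2^{-j_k}F_kx_{j_k}$. By (\ref{entries}), the norms of the $z_k$
with $j_k>k$ add up to at most $\alpha(x)$. If $j_k\le k$, then
$\|z_k\|_{(r)}\le C\|U_k\Lambda_kx\|_{(r)}$ for $r\le R_k$, and
$|\supp z_k|\le\dim L_k\le|H_k|$. Lemma 2, now with the sets
$\{CU_k\Lambda_kx\}$, shows that the sum of these $z_k$ has norm at most
$2C_1C\|Tx\|$. Therefore $\beta(x)\le(1+2C_1)C\|Tx\|$.
\end{proof}

It remains to adapt the partition to a projection, which is done by a blocking
argument of Johnson--Zippin type \cite{JZ}. As in \cite{K}, the last step is
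Pe\l czy\'nski's decomposition method \cite{P}.

\head{Theorem 9.} Every infinite dimensional complemented subspace of $S$ is
isomorphic to $S$.

\begin{proof}
Let $P$ be a projection of $S$ onto an infinite dimensional subspace $Y$. Since
$S$ is reflexive, its basis is shrinking. Hence we can choose the partition
$(F_k)$ inductively so that
\[
\|G_kP(\Id-G_{k+1})\|\le2^{-k},\qquad\|(\Id-G_{k+1})PG_k\|\le2^{-k}
\qquad(k\in\N).
\]
Form the corresponding space $W$, and put $\tilde Px=(Px_j)_j$ for $x\in W_0$.
We first show that $\tilde P$ is bounded.

For $|k-l|\ge2$ let $\varepsilon_{kl}=2^{2-\max\{k,l\}}$. The sum of all these
numbers is $4$, and
\[
\|F_kPF_l\|\le\varepsilon_{kl},\qquad
\mu(\Lambda_k\tilde P\Lambda_lx)\le\varepsilon_{kl}\,\mu(\Lambda_lx).
\]
Indeed, on each term $x_j$ the operator $\Lambda_k\tilde P\Lambda_l$ acts as
$APF_l$ with $A\subset G_{l-2}$ if $l\ge k+2$, and as $F_kPA$ with
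$A\subset G_{k-2}$ if $k\ge l+2$. It follows that
\[
\mu(\Lambda_k\tilde Px)\le\|P\|\sum_{|l-k|\le1}\mu(\Lambda_lx)
+\alpha(x)\sum_{|l-k|\ge2}\varepsilon_{kl}.
\]
By subsymmetry, $\alpha(\tilde Px)\le(3\|P\|+4)\alpha(x)$.

For $\delta\in\{-1,0,1\}$ let $P_\delta=\sum_kF_kPF_{k+\delta}$, where
$F_0=\emptyset$. Each partial sum of this series is the average over signs
$\epsilon_k=\pm1$ of the operators
$(\sum\epsilon_kF_k)P(\sum\epsilon_kF_{k+\delta})$. So the series converges
strongly and $\|P_\delta\|\le\|P\|$. For any sequence $(j_k)$,
\begin{align*}
\sum_k2^{-j_k}F_kPx_{j_k}
={}&\sum_{\delta=-1}^1P_\delta\Big(\sum_k2^{-j_k}F_{k+\delta}x_{j_k}\Big)\\
&+\sum_{|k-l|\ge2}2^{-j_k}F_kPF_lx_{j_k}.
\end{align*}
The vectors in parentheses have norm at most $\beta(x)$. Using (\ref{entries})
in the last sum, we get $\beta(\tilde Px)\le3\|P\|\beta(x)+4\alpha(x)$. Thus
$\tilde P$ extends to a bounded projection on $W$. Denote its range by $Z$.

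Next consider the shifts $\sigma x=(0,x_1,x_2,\dots)$ and
$\tau x=(x_2,x_3,\dots)$. With $\Lambda_0=0$ we have
\[
\mu(\Lambda_k\sigma x)\le\mu(\Lambda_{k-1}x)+\mu(\Lambda_kx),\qquad
\mu(\Lambda_k\tau x)\le\mu(\Lambda_kx)+\mu(\Lambda_{k+1}x).
\]
Also $\beta(\sigma x)\le\beta(x)/2$ and $\beta(\tau x)\le2\beta(x)$. Hence both
shifts have norm at most $2$ on $W$. By (\ref{entries}), the map
$x\mapsto(x_1,\tau x)$ is therefore an isomorphism of $W$ onto $S\oplus W$, with
inverse $(y,x)\mapsto(y,0,0,\dots)+\sigma x$. It carries $\tilde P$ to
$P\oplus\tilde P$, so
\[
Z\approx Y\oplus Z.
\]

By Proposition 8, $S\approx Z\oplus X$ for some space $X$. Adding $X$ to both
sides of the last relation gives $S\approx Y\oplus S$. On the other hand, $Y$
contains a complemented copy of $S$ by Statement 2, and $S\approx S\oplus S$ by
subsymmetry. Hence $Y\approx Y\oplus S$ as well, and $Y\approx S$.
\end{proof}

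We return to the sums considered in \cite{K}. The condition in the next result
says that the spaces $X_k$ have local unconditional structure in the sense of
Y. Gordon and D.R. Lewis \cite{GL}, with a uniform constant.

\head{Corollary 10.} Let $X_1,X_2,\dots$ be non-zero finite dimensional spaces.
Then $(\sum\oplus X_k)_S\approx S$ if and only if there are finite dimensional
spaces $L_k$ with 1-unconditional bases and operators $A_k:X_k\to L_k$,
$B_k:L_k\to X_k$ such that $B_kA_k=\Id$ and $\sup_k\|A_k\|\,\|B_k\|<\infty$. In
particular,
\[
S\approx\Big(\sum_{k=1}^\infty\oplus\ \ell_{p_k}^{n_k}\Big)_S
\qquad\text{for all }n_k\in\N\text{ and }1\le p_k\le\infty.
\]

\begin{proof}
Given such $L_k$, let $\phi_r^k$ be the norm of $L_k$ for every $r$, and choose
$U_k$ as for Proposition 7. By (\ref{copy}), Statement 2 and Lemma 2 with
$\mathcal Y_k=\{C\|a_k\|e_k\}$,
\[
C^{-1}\Big\|\sum\|a_k\|e_k\Big\|\le\Big\|\sum U_ka_k\Big\|
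\le2C_1C\Big\|\sum\|a_k\|e_k\Big\|.
\]
So $(\sum\oplus L_k)_S$ embeds complementably in $S$. After normalizing
$\|A_k\|=1$, the diagonal operators $(A_k)$ and $(B_k)$ show that the same is
true of $(\sum\oplus X_k)_S$. Now apply Theorem 9.

Conversely, if the sum is isomorphic to $S$, there are uniformly bounded
operators $A_k:X_k\to S$ and $B_k:S\to X_k$ with $B_kA_k=\Id$. For a long enough
initial interval $E$, depending on $k$, we have $\|B_kEA_k-\Id\|\le1/2$. Then
$EA_k$ and $(B_kEA_k)^{-1}B_k$ factor the identity of $X_k$ through $L_k=ES$.
\end{proof}

One dimensional graded lattices already suffice to answer the question at the
end of \cite{K}.

\head{Corollary 11.} For each $0<\theta\le1/4$ the space $S$ has a subsymmetric
basis $(u_k)$ for which $\|\sum_{k=1}^Ku_k\|$ is equivalent to
$Kf(K)^{\theta-1}$. Hence $S$ has a continuum of mutually non-equivalent
subsymmetric bases.

\begin{proof}
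Take $L_k=\R$ and $\phi_r^k(a)=f(r)^\theta|a|$, and require in addition to
(\ref{ranges}) that $f(R_{k+1})^\theta\ge|H_k|$. Put $u_k=U_k(1)$. By
Proposition 7 and Theorem 9, the block basis $(u_k)$ spans a space isomorphic
to $S$. The estimate
\begin{equation}\label{theta}
\|u_k\|_{(r)}\le Cf(r)^\theta
\end{equation}
holds for $r\le R_k$ by (\ref{copy}), and for $r>R_{k+1}$ because
$\|u_k\|_{(r)}\le C|H_k|$. So for each $r$ it fails for at most one $k$. If
$(n_k)$ and $(m_k)$ are strictly increasing, then by (\ref{copy}) and
(\ref{theta}) Lemma 2 applies to $x_k=a_ku_{n_k}$ and
$\mathcal Y_k=\{C^2a_ku_{m_k}\}$. Thus all subsequences of $(u_k)$ are
uniformly equivalent, and $(u_k)$ is subsymmetric.

Given $K$, choose successive $v_1,\dots,v_K$ among the $u_k$ with $R_k\ge K^2$.
The lower estimate follows from
\[
2f(K)\Big\|\sum v_k\Big\|\ge\Big\|\sum v_k\Big\|_{(K^2)}
\ge\sum\|v_k\|_{(K)}\ge C^{-1}Kf(K)^\theta.
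\]
For the upper one take $r_0=K^2$ and $\psi=2CKf(K)^{\theta-1}g_K$. Then
$\|v_k\|_{(r_0)}\le\psi(K)/K$ and $p_\psi(I)\ge2Cf(K)^\theta|I|/f(|I|)$ for
non-empty $I$. For $r>r_0$, allowing for one exception in (\ref{theta}), we get
\[
\sum_{k\in I}\|v_k\|_{(r)}\le Cf(r)\big(1+|I|f(K)^{\theta-1}\big)
\le f(r)\,p_\psi(I).
\]
By Lemma 3, $\|\sum v_k\|\le12C_1CKf(K)^{\theta-1}$.
\end{proof}

\head{Remark.} The dual $S^*$ is prime too. By reflexivity, each of its
infinite dimensional complemented subspaces is isomorphic to the dual of an
infinite dimensional complemented subspace of $S$.

\head{Question.} Are the superreflexive complementably minimal spaces obtained
from $S$ by interpolation in \cite{CKKM} prime?
\medskip

\begin{thebibliography}{CKKM}

\bibitem[AS]{AS} G. Androulakis and Th. Schlumprecht, \emph{The Banach space
$S$ is complementably minimal and subsequentially prime}, Studia Math.
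\textbf{156} (2003), 227--242. Results are numbered as in arXiv:math/0112273.

\bibitem[CKKM]{CKKM} P.G. Casazza, N.J. Kalton, D. Kutzarova and M. Masty\l o,
\emph{Complex interpolation and complementably minimal spaces}, Lecture Notes
in Pure and Appl. Math. \textbf{175}, Dekker, 1996, 135--143.

\bibitem[GL]{GL} Y. Gordon and D.R. Lewis, \emph{Absolutely summing operators
and local unconditional structures}, Acta Math. \textbf{133} (1974), 27--48.

\bibitem[GM]{GM} W.T. Gowers and B. Maurey, \emph{Banach spaces with small
spaces of operators}, Math. Ann. \textbf{307} (1997), 543--568.

\bibitem[JZ]{JZ} W.B. Johnson and M. Zippin, \emph{On subspaces of quotients of
$(\sum G_n)_{\ell_p}$ and $(\sum G_n)_{c_0}$}, Israel J. Math. \textbf{13}
(1972), 311--316.

\bibitem[JKO]{JKO} M. Junge, D. Kutzarova and E. Odell, \emph{On asymptotically
symmetric Banach spaces}, Studia Math. \textbf{173} (2006), 203--231.

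\bibitem[K]{K} D. Kutzarova, \emph{Remarks about Schlumprecht space},
arXiv:math/9802129 (1998).

\bibitem[KL]{KL} D. Kutzarova and P.K. Lin, \emph{Remarks about Schlumprecht
space}, Proc. Amer. Math. Soc. \textbf{128} (2000), 2059--2068.

\bibitem[L1]{L1} J. Lindenstrauss, \emph{On complemented subspaces of $m$},
Israel J. Math. \textbf{5} (1967), 153--156.

\bibitem[L2]{L2} J. Lindenstrauss, \emph{A remark on symmetric bases}, Israel
J. Math. \textbf{13} (1972), 317--320.

\bibitem[M]{M} A. Manoussakis, \emph{On the structure of a certain class of
mixed Tsirelson spaces}, Positivity \textbf{5} (2001), 193--238.

\bibitem[P]{P} A. Pe\l czy\'nski, \emph{Projections in certain Banach spaces},
Studia Math. \textbf{19} (1960), 209--228.

\bibitem[S]{S} Th. Schlumprecht, \emph{An arbitrarily distortable Banach
space}, Israel J. Math. \textbf{76} (1991), 81--95.

\end{thebibliography}
\end{document}
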